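\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lm}{Lemma}[section]
\newtheorem{pr}[lm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[lm]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newcommand{\cftf}{$C(4)$--$T(4)$}
\newcommand{\E}{\mathbb{E}}

\title[Fixed points in small cancellation and systolic complexes]{Global fixed points for actions on graphical small cancellation complexes and systolic complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graphical small cancellation and systolicity are two combinatorial forms of nonpositive curvature. We show that a finitely generated torsion group acting on a simply connected graphical $C(6)$ or \cftf{} complex has a fixed point, with no assumption of freeness or local finiteness. It follows that all torsion subgroups of graphical $C(6)$ groups are finite. This answers two questions of Duda and Gui. We also show that every locally elliptic action of a finitely generated group on a finite-dimensional systolic complex has a fixed point, as conjectured by Haettel and Osajda. In particular, systolic groups have no infinite torsion subgroups.
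\end{abstract}

\maketitle

\section{Introduction}

In graphical small cancellation theory the relators of a presentation are graphs rather than cycles. This flexibility lies behind the known constructions of groups containing expanders \cite{Gromov,Osajda}. A graphical presentation is an immersion of graphs $\coprod_i\Gamma_i\to\Theta$, with each $\Gamma_i$ finite and connected. It determines a \textbf{graphical complex} $X$ with $1$-skeleton $X^1=\Theta$ and \textbf{graphical cells} $\Gamma_i$. Coning off every cell gives the \textbf{non-thickened realization} $X_c$, whose fundamental group is the group presented. If $X$ is simply connected and $C(6)$, then the intersection pattern of its cells is described by a systolic complex \cite{OPryt}.

Nonpositively curved groups are expected to have no infinite torsion subgroups. Duda and Gui \cite{DG} proved this for graphical \cftf{} groups. In graphical $C(6)$ groups they handled the torsion subgroups that are ``not essentially $C(6)$'', and asked whether the others can be infinite. They cannot.

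\begin{theorem}\label{thm:A}
In a group given by a possibly infinite graphical $C(6)$ presentation, every torsion subgroup is finite.
\end{theorem}

\begin{theorem}\label{thm:B}
In a systolic group, that is, a group acting properly and cocompactly on a systolic complex, every torsion subgroup is finite.
\end{theorem}

Both statements come from local-to-global fixed point theorems. Call an automorphism $g$ of $X$ \textbf{hyperbolic} if $d(x,g^nx)$ grows linearly in $n$, where $d$ is the graph metric on the $1$-skeleton of $X_c$.

\begin{theorem}\label{thm:C}
Let a group $G$ act by automorphisms on a simply connected graphical $C(6)$ or \cftf{} complex $X$.
\begin{enumerate}
\item Suppose that $G=\langle s_1,\dots,s_n\rangle$ and that each of the elements $s_i$ and $s_is_j$, $i<j$, has a positive power fixing a point of $X_c$. Then $G$ fixes a point of $X_c$ or contains a hyperbolic element. In particular, if $G$ is a finitely generated torsion group, then it fixes a point.
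\item Suppose that $G$ is a torsion group and that the stabilizers of vertices of $X^1$ have uniformly bounded order. Then $G$ is finite. If moreover $G$ is nontrivial and acts freely on $X^1$, then it stabilizes a graphical cell.
\end{enumerate}
\end{theorem}

An action is \textbf{locally elliptic} if each cyclic subgroup has bounded orbits.

\begin{theorem}\label{thm:D}
A finitely generated group acting locally elliptically by automorphisms on a finite-dimensional systolic complex stabilizes a simplex.
\end{theorem}

Neither theorem assumes local finiteness. We now relate them to earlier work. The main theorem of \cite{DG} is Theorem~\ref{thm:C}(2) for actions that are free on $X^1$ and, in the $C(6)$ case, not essentially $C(6)$. It extends a theorem of Duda \cite{Duda} on classical complexes. The second question in \cite{DG} is whether freeness can be traded for finite generation. Finiteness of $G$ is then lost, since any group acts trivially, but Theorem~\ref{thm:C}(1) shows that the fixed point survives. That statement also covers all locally elliptic actions of finitely generated groups on locally finite complexes; for \cftf{} these were treated by Haettel and Osajda \cite{HO}. The $C(3)$--$T(6)$ case is known \cite{Duda,Gui}. It rests on the theorem of Norin, Osajda and Przytycki \cite{NOP} on $2$-dimensional CAT(0) complexes.

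Theorem~\ref{thm:D} is the systolic case of the Meta-Conjecture of \cite{HO}. Haettel and Osajda proved that conjecture for graphs of finite combinatorial dimension and for strongly rigid actions on $18$-systolic complexes. Prytu{\l}a \cite{Pryt} gave a geometric proof that an infinite systolic group is not itself torsion. The CAT(0) counterpart of Theorem~\ref{thm:B} was recently proved by Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW}, and Schillewaert \cite{Sch} extended their method to locally elliptic actions with a uniform elliptic gap. Those proofs use random walks and a CAT(0) metric, which is not available in our setting.

For Theorem~\ref{thm:C} we show that a cocompact subcomplex of $X_c$ either collapses to a graph or produces a hyperbolic element, and then apply Serre's criterion for trees. Collapsing free edges in order to extend geodesics is an idea used by Ballmann and Brin \cite{BB} and by Osajda and Przytycki \cite{OPrz}. For Theorem~\ref{thm:D} we follow \cite{NOP} in associating a surface to a pair of elements, and we study it in the spirit of Elsner's systolic minimal surfaces \cite{Els}. This gives a vertex moved a bounded distance by both elements. We then pass from pairs to arbitrary finite sets, and from bounded displacement to a fixed point.

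Haettel and Osajda expect Theorem~\ref{thm:D} to hold in infinite dimension as well. Our proof does not give this.

\begin{question}
Does every locally elliptic action of a finitely generated group on an infinite-dimensional systolic complex have bounded orbits?
\end{question}

Lastly, Theorem~\ref{thm:B} extends the \textbf{automatic continuity} theorem of \cite{DG} to all systolic groups.

\begin{theorem}\label{thm:E}
Let $H$ be a subgroup of a systolic group, with the discrete topology, and let $L$ be a locally compact Hausdorff group. A homomorphism $L\to H$ that is not continuous maps some open normal subgroup of $L$ onto a finite group.
\end{theorem}

\subsection*{Structure of the paper}
Section~\ref{sec:prel} collects the results we quote. Sections~\ref{sec:ext} and~\ref{sec:collapse} concern graphical complexes, and Sections~\ref{sec:bounded}--\ref{sec:distant} concern systolic complexes. These two parts are independent. Theorems~\ref{thm:A}--\ref{thm:D} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:E} in Section~\ref{sec:ac}.

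\section{Preliminaries}\label{sec:prel}

\subsection{Systolic complexes}
A simplicial complex $Y$ is \textbf{systolic} if it is simply connected and its vertex links are flag and have no induced cycles of length $4$ or $5$. Equivalently, $Y$ is the flag complex of a connected graph with no isometrically embedded cycle of length greater than $3$ \cite[Theorem 8.1]{Chepoi}. We identify simplices with their vertex sets and write $d$ for the graph metric. The notation $u\simeq v$ means that $u$ and $v$ are equal or adjacent.

A nonempty full subcomplex $H$ is \textbf{convex} if it contains all geodesics between its vertices. Let $S_n(H)$ be the full subcomplex on the vertices at distance $n$ from $H$. For a simplex $\sigma\subset S_n(H)$ with $n\geq1$, the \textbf{projection} $\pi(\sigma)=\pi_H(\sigma)$ is the set of vertices of $S_{n-1}(H)$ adjacent to all vertices of $\sigma$. Note that $\pi$ reverses inclusions. We use the following facts from \cite[\S1 and \S7]{JS}; see also \cite{Chepoi}.

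\begin{itemize}
\item[(S1)] $Y$ has no induced cycle of length $4$ or $5$. Hence a quadrilateral or pentagon whose consecutive vertices are related by $\simeq$ can be triangulated by diagonals whose ends are related by $\simeq$.
\item[(S2)] If $H$ is convex, then balls around $H$ are convex, and each $\pi_H(\sigma)$ is a nonempty set of pairwise adjacent vertices.
\end{itemize}
The next fact is immediate from (S1).
\begin{itemize}
\item[(S3)] Let $a,b\in S_n(H)$ be adjacent, $c\in\pi(a)\setminus\pi(b)$ and $e\in\pi(b)\setminus\pi(a)$. Then $c\not\simeq e$, and $c,e$ have no common neighbour in $S_{n-2}(H)$.
\end{itemize}

Now let $Y$ be finite-dimensional, so that projections are simplices. For vertices $x,z$ put $[x,z]_j=\pi_z^j(x)$ if $0\leq j\leq d(x,z)$, and $[x,z]_j=z$ for larger $j$. This is the directed geodesic from $x$ to $z$ of \cite[\S9]{JS}. Choosing a vertex in each term gives a geodesic, which we call a \textbf{directed path}.

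\begin{itemize}
\item[(S4)] \cite[Proposition 11.2]{JS} The distance between a vertex of $[x,z]_j$ and a vertex of $[x',z']_j$ is at most a universal constant times $1+d(x,x')+d(z,z')$.
\end{itemize}

Let $\E$ be the equilaterally triangulated plane, and $\E_R$ its ball of radius $R$ about a vertex $0$. A \textbf{flat} is a simplicial map $E\colon\E\to Y$ that is isometric on vertices.

\begin{itemize}
\item[(S5)] \cite[Theorem 5.4]{Els} Let $\mathrm{Th}(E)$ be the full subcomplex spanned by all flats at finite Hausdorff distance from a flat $E$. There is a unique simplicial map $r\colon \mathrm{Th}(E)\to\E$ with $rE=\mathrm{id}$. It restricts to an isometry on every flat in $\mathrm{Th}(E)$, and every section of $r$ over the vertices of $\E$ is a flat.
\end{itemize}

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. For vertices $o_n\in Y$, let $\lim_\omega(Y,o_n)$ be the flag complex of the ultralimit of the pointed graphs $(Y^1,o_n)$, taken without rescaling. A finite clique or an isometric cycle in the limit yields one of the same size in $Y$. Thus the limit is systolic and finite-dimensional.

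\subsection{Simply connected graphical complexes}
We use the definitions and conventions of \cite[\S\S2--3]{DG}. In particular, presentations are simplified, meaning that no two cells are isomorphic over $\Theta$. A \textbf{piece} is an immersed path in $\Theta$ with two lifts to cells that do not differ by an isomorphism over $\Theta$. Condition $C(p)$ says that no immersed cycle in a cell is a concatenation of fewer than $p$ pieces. Condition $T(4)$ says that no reduced disc diagram has an interior vertex of degree $3$.

Let $X$ be simply connected and $C(6)$ or \cftf. We may assume that every edge of $X^1$ lies in a cell. Indeed, an edge in no cell is not a loop, and we attach along it a triangular cell with one new vertex. This creates no nontrivial pieces and preserves the small cancellation conditions. The new realization retracts equivariantly onto the old one, so it suffices to prove Theorem~\ref{thm:C} for the new complex.

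The following facts are proved in \cite{OPryt} for $C(6)$, and in \cite[\S6]{Helly} and \cite[\S5]{DG} for \cftf. They are collected in \cite[\S\S4--7]{DG}.

\begin{itemize}
\item[(G1)] Cells embed in $X^1$. A finite family of at least two distinct, pairwise intersecting cells intersects in a nonempty tree.
\item[(G2)] In the $C(6)$ case, the nerve $W$ of the family of cells is systolic. (It may be infinite-dimensional.)
\item[(G3)] In the \cftf{} case, among three pairwise intersecting cells one contains the intersection of the other two. The bipartite incidence graph $\mathcal I$ between vertices of $X^1$ and cells is the $1$-skeleton of a quadric complex.
\end{itemize}
The $1$-skeleton of a quadric complex is a modular graph \cite{Hoda,Bandelt}, which gives:
\begin{itemize}
\item[(G4)] Two distinct vertices of $\mathcal I$ that have a common neighbour, and lie at distance $n$ from a base vertex, have a common neighbour at distance $n-1$ from it.
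\end{itemize}

\section{Extension of geodesics in graphical complexes}\label{sec:ext}

In this section and the next, $X$ is as above. Put $r=2$ in the $C(6)$ case and $r=1$ in the \cftf{} case. For a cell $\Gamma$, let $L(\Gamma)$ be the graph whose vertices are the other cells meeting $\Gamma$, two of them being adjacent if they intersect.

\begin{df}
Let $\Gamma'\in L(\Gamma)$. An edge $e$ of $\Gamma$ is \textbf{opposite} to $\Gamma'$ in $\Gamma$ if no cell at distance at most $r$ from $\Gamma'$ in $L(\Gamma)$ contains $e$. A sequence $\Gamma_0,e_0,\Gamma_1,e_1,\dots$ is \textbf{straight} if $\Gamma_i\neq\Gamma_{i+1}$ and $e_i$ is an edge of $\Gamma_i\cap\Gamma_{i+1}$ for all $i$, and $e_i$ is opposite to $\Gamma_{i-1}$ in $\Gamma_i$ for $i\geq1$.
\end{df}

\begin{lm}\label{lm:opposite}
If $\Gamma'\in L(\Gamma)$, then every embedded cycle $C\subset\Gamma$ has an edge opposite to $\Gamma'$.
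\end{lm}

\begin{proof}
Suppose not. For each edge of $C$ choose a path of length at most $r$ in $L(\Gamma)$ from $\Gamma'$ to a cell containing that edge. Let $\mathcal N$ be the finite set of cells on these paths. By (G1) and the nerve theorem, the graph $U=\bigcup_{\Delta\in\mathcal N}(\Gamma\cap\Delta)$ is homotopy equivalent to the flag complex $N$ spanned by $\mathcal N$ in $L(\Gamma)$.

If $r=1$, then $N$ is a cone. If $r=2$, then every vertex of $N$ is within distance $2$ of $\Gamma'$ in $N$, so $\pi_1(N)$ is generated by loops of length at most $5$. These are trivial by (S1), since $N$ is a full subcomplex of $W$. In both cases $U$ is a tree, contradicting $C\subset U$.
\end{proof}

\begin{lm}\label{lm:straight}
In a straight sequence, $d_W(\Gamma_0,\Gamma_i)=i$ in the $C(6)$ case, and $d_{\mathcal I}(\Gamma_0,\Gamma_i)=2i$ in the \cftf{} case.
\end{lm}

\begin{proof}
Let $h$ be the distance from $\Gamma_0$ in $W$ or $\mathcal I$.

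\emph{The $C(6)$ case.} We show by induction that $h(\Gamma_i)=i$ and $\pi(\Gamma_i)=\{\Gamma_{i-1}\}$. This is clear for $i=1$; assume it for $i$. By (S2), a neighbour $\Delta$ of $\Gamma_i$ with $h(\Delta)\leq i$ satisfies $\Delta\simeq\Gamma_{i-1}$. The cell $\Gamma_{i+1}$ is at distance at least $3$ from $\Gamma_{i-1}$ in $L(\Gamma_i)$, so it is neither equal nor adjacent to such a $\Delta$. Hence $h(\Gamma_{i+1})=i+1$. A second element of $\pi(\Gamma_{i+1})$ would be such a $\Delta$, so $\pi(\Gamma_{i+1})=\{\Gamma_i\}$.

\emph{The \cftf{} case.} We show by induction that $h(\Gamma_i)=2i$ and that the vertices of $\Gamma_i$ with $h=2i-1$ are those of $\Gamma_{i-1}\cap\Gamma_i$. This is clear for $i=1$; assume it for $i$. By (G4), every $\Delta\in L(\Gamma_i)$ with $h(\Delta)=2i$ meets $\Gamma_{i-1}\cap\Gamma_i$. By straightness, $\Gamma_{i+1}$ is disjoint from $\Gamma_{i-1}$. So the vertices of $\Gamma_i\cap\Gamma_{i+1}$ have $h=2i+1$, and $h(\Gamma_{i+1})=2i+2$.

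Suppose a vertex $u\in\Gamma_{i+1}\setminus\Gamma_i$ has $h(u)=2i+1$. By (G4), some cell $\Delta$ with $h(\Delta)=2i$ contains $u$ and an end of $e_i$. Then $\Delta$ meets $\Gamma_{i-1}\cap\Gamma_i$, so $\Delta\cap\Gamma_i\not\subset\Gamma_{i+1}$. Also $\Delta\cap\Gamma_{i+1}\not\subset\Gamma_i$, because of $u$. By (G3), $\Delta$ contains $\Gamma_i\cap\Gamma_{i+1}$ and hence $e_i$. This is impossible, as $e_i$ is opposite to $\Gamma_{i-1}$.
\end{proof}

\section{Without hyperbolic elements, cocompact subcomplexes collapse}\label{sec:collapse}

Subdivide $X_c$ by bisecting each edge of $X^1$ and joining the midpoint to the tips of the cones over that edge. Each triangle now has one original vertex, one midpoint and one tip. So an automorphism stabilizing an edge or a triangle fixes it pointwise. In this section $G$ acts on $X$ and has no hyperbolic element.

\begin{lm}\label{lm:collapse}
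Every $G$-invariant subcomplex $Z\subset X_c$ with finitely many orbits of cells retracts equivariantly onto a subgraph.
\end{lm}

\begin{proof}
If an edge of $Z$ lies in exactly one triangle of $Z$, push that triangle onto its other two sides, and do the same to all its translates. This is an equivariant retraction that lowers the number of orbits of triangles. We may therefore assume that $Z$ has no such edge. Suppose that $Z$ still contains a triangle.

For a graphical cell $\Gamma$, let $\Lambda_\Gamma\subset\Gamma$ be the union of the half-edges that are bases of triangles of $Z$ in the cone over $\Gamma$. By our assumption, $\Lambda_\Gamma$ has no vertex of degree $1$. It is thus a union of whole edges, and it contains an embedded cycle if it is nonempty. Again by our assumption, every edge $e$ of $\Lambda_\Gamma$ lies in $\Lambda_{\Gamma'}$ for some $\Gamma'\neq\Gamma$. There are finitely many orbits of pairs $(\Gamma,e)$ with $e\subset\Lambda_\Gamma$. Choose such a $\Gamma'$ for one pair in each orbit, and let $\mathcal T$ be the set of all translates of the resulting triples $(\Gamma,e,\Gamma')$.

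Given $(\Gamma,e,\Gamma')\in\mathcal T$, Lemma~\ref{lm:opposite} provides an edge $e'\subset\Lambda_{\Gamma'}$ opposite to $\Gamma$ in $\Gamma'$, and $(\Gamma',e')$ extends to a triple in $\mathcal T$. So there is an infinite straight sequence with all $t_i=(\Gamma_i,e_i,\Gamma_{i+1})$ in $\mathcal T$. Choose $i<j$ and $g\in G$ with $gt_i=t_j$. Straightness is a condition on consecutive triples. Hence
\[
t_i,\dots,t_{j-1},\ gt_i,\dots,gt_{j-1},\ g^2t_i,\dots
\]
is straight too. By Lemma~\ref{lm:straight}, the distance from $\Gamma_i$ to $g^n\Gamma_i$ in $W$ or $\mathcal I$ grows linearly. A path of length $\ell$ between two tips in the unsubdivided $X_c$ gives a path of length at most $2\ell$ in $W$ or $\mathcal I$. Thus $g$ is hyperbolic, a contradiction.
\end{proof}

\begin{pr}\label{pr:tree}
Let a group $Q$ act on a simply connected $2$-complex $P$ with finitely many orbits of cells. Let $\varphi\colon P\to X_c$ be continuous and equivariant for a homomorphism $Q\to G$. Then $\varphi$ factors equivariantly through a tree on which $Q$ acts without inversions.
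\end{pr}

Here the factorization is understood after composing $\varphi$ with an equivariant retraction of a subcomplex containing its image, and this retraction fixes all vertices. Precisely, there are continuous equivariant maps $P\to T\to X_c$, with $T$ a tree, whose composition agrees with $\varphi$ on the preimage of the vertex set of $X_c$.

\begin{proof}
The image of $\varphi$ lies in a subcomplex $Z$ as in Lemma~\ref{lm:collapse}. The retraction constructed there removes no vertex. Compose $\varphi$ with it, and lift the result to the universal cover $T$ of the component of the graph that contains the image. Each element of $Q$ has a unique lift to $T$ compatible with the map $P\to T$. These lifts define the action.
\end{proof}

\section{A group with bounded orbits stabilizes a simplex}\label{sec:bounded}

From here to the end of Section~\ref{sec:distant}, $Y$ is a finite-dimensional systolic complex. For locally finite $Y$ the next lemma is due to Chepoi and Osajda \cite{CO}; see \cite{Polat} for related results on infinite graphs. We include a proof in the generality needed. Its last step follows the theory of strong collapses \cite{BM}.

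\begin{lm}\label{lm:bounded}
A group acting on $Y$ with bounded orbits stabilizes a simplex.
\end{lm}

\begin{proof}
Intersecting large balls about the points of an orbit gives a bounded invariant convex subcomplex $K$. Fix $z\in K$ and let $\pi=\pi_z$. The \emph{rank} of $v\in S_n(z)$ is the sequence of cardinalities $|\pi^j(v)|$ for odd $j\leq n$. We compare ranks at the last place where they differ. Since $\pi^2$ preserves inclusions, $\pi^j(w)\subsetneq\pi^j(v)$ for one odd $j$ implies that $w$ has smaller rank than $v$.

\emph{Step 1. If $w,w'$ are neighbours of $v$ in $S_n(z)$ of rank at least that of $v$, then $\pi(vw)$ and $\pi(vw')$ are nested.}

Call a triple $(\mu,\nu,\nu')$ of simplices in one sphere \emph{bad} if $\mu\cup\nu$ and $\mu\cup\nu'$ are simplices whose projections $I$ and $I'$ are not nested. We claim that then $\pi(\nu)\subsetneq\pi(\mu)$, or $\pi(\nu')\subsetneq\pi(\mu)$, or $(\pi^2\mu,\pi^2\nu,\pi^2\nu')$ is bad. Step 1 follows by iterating the claim, starting from $(v,w,w')$.

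If $\pi(\nu)\subset\pi(\mu)$, then $\pi(\nu)=I\subsetneq\pi(\mu)$, and likewise for $\nu'$. So assume that neither inclusion holds. Take $p\in I\setminus I'$, $p'\in I'\setminus I$ and $q\in\pi(\nu)\setminus\pi(\mu)$. As $p'\in\pi(\mu)\setminus\pi(\nu)$, (S3) gives $\pi(q)\cap\pi(p')=\emptyset$. Hence $\pi^2\nu\subset\pi(p)\setminus\pi(p')$, and symmetrically $\pi^2\nu'\subset\pi(p')\setminus\pi(p)$. By (S3) again, $\pi^3\nu\cap\pi^3\nu'=\emptyset$. Since $\pi^2\mu\subset\pi(p)\cap\pi(p')$, the projected triple is bad.

\emph{Step 2.} Say that $u$ \emph{dominates} $v$ in a subcomplex if $x\simeq v$ implies $x\simeq u$ for all its vertices $x$. Delete the vertices of $K\setminus\{z\}$ in finitely many rounds. In each round, delete all vertices of least rank in the outermost remaining sphere. By Step 1, each deleted vertex $v$ is dominated in the current subcomplex by a vertex of $\pi(v)$. Sending vertices to dominating vertices preserves $\simeq$. Composing these retractions, we get self-maps $f_0=\mathrm{id},f_1,\dots,f_N$ of the vertex set of $K$, with $f_N$ constant and
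\[
u\simeq v\ \Longrightarrow\ f_i(u)\simeq f_{i+1}(v).
\]

\emph{Step 3.} We show by induction on $N$ that an invariant full subcomplex $K$ with such maps contains an invariant simplex. If $N\leq1$, take the set of vertices related by $\simeq$ to all of $K$. Otherwise let $K'$ be spanned by the vertices whose closed neighbourhood in $K$ is maximal under inclusion. It is invariant. A chain of dominating vertices spans a simplex, so by finite dimension there is a retraction $\rho\colon K\to K'$ sending each vertex to one that dominates it. For $u\in K'$ the vertex $f_1(u)$ dominates $u$, and so has the same closed neighbourhood. Therefore $\mathrm{id},\rho f_2,\dots,\rho f_N$ is a shorter sequence of the same kind for $K'$.
\end{proof}

\section{Taut diagrams and curvature}\label{sec:taut}

A \textbf{diagram} consists of a compact connected surface $\Sigma$ with a cell structure whose faces have at most three sides, a homomorphism $\pi_1\Sigma\to\mathrm{Aut}(Y)$, and an equivariant map from the vertices of the universal cover $\widetilde\Sigma$ to those of $Y$. We require the ends of each edge to be sent to vertices related by $\simeq$. Loops and multiple edges are allowed. When $d$ or $\simeq$ is applied to vertices of $\widetilde\Sigma$, it refers to their images in $Y$. A vertex is \textbf{flat} if it is interior and has degree $6$.

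\begin{df}
A diagram is \textbf{taut} if all faces are triangles, all interior vertices have degree at least $6$, and the following hold in $\widetilde\Sigma$.
\begin{itemize}
\item[(F1)] Nonconsecutive vertices of the hexagon around a flat vertex are not related by $\simeq$.
\item[(F2)] No vertex of $Y$ is related by $\simeq$ to all eight vertices surrounding an edge with flat ends.
\end{itemize}
\end{df}

\begin{lm}\label{lm:taut}
\begin{enumerate}
\item Every closed path of length at least $3$ in $Y$ bounds a taut disc.
\item Suppose that each of $f,g,fg\in\mathrm{Aut}(Y)$ stabilizes a simplex. Then there is a taut pair of pants, with at most two edges on each boundary component, whose standard generators of $\pi_1$ are sent to $f$ and $g$.
\end{enumerate}
\end{lm}

\begin{proof}
Diagrams with all these properties except tautness exist, because $Y$ is simply connected and, in (2), each of $f,g,fg$ moves some vertex by at most $1$. Choose one with the fewest vertices, and then with the fewest edges.

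A face with at most two sides is not all of $\Sigma$. It therefore shares an edge with another face, and that edge could be erased. So all faces are triangles. Next, consider a simple closed curve of one or two edges in the interior of $\Sigma$. If it bounds a disc, replace the disc by a single face. Otherwise it is parallel to a boundary component of the pair of pants, and we cut off the annulus between them. Both moves contradict minimality, so there is no such curve.

It follows that erasing an interior vertex of degree $k$ leaves a face with $k$ sides. Likewise, erasing two adjacent flat vertices leaves a face with eight sides. If $k\leq5$, or if $k=6$ and (F1) fails, then by (S1) the first face can be subdivided without new vertices. If (F2) fails, then the second face can be subdivided with one new vertex. Again this contradicts minimality.
\end{proof}

Let $k_v$ be the number of angles of triangles at a vertex $v$. Euler's formula gives the combinatorial Gauss--Bonnet identity
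\begin{equation}\label{eq:GB}
\sum_{v\notin\partial\Sigma}(6-k_v)+\sum_{v\in\partial\Sigma}(3-k_v)=6\chi(\Sigma).
\end{equation}
A \textbf{polygonal disc} is a taut disc whose boundary is a concatenation of at most six geodesics of $Y$, called its sides.

\begin{lm}\label{lm:few}
A polygonal disc has at most $12$ interior vertices that are not flat, and their degrees sum to at most $84$.
\end{lm}

\begin{proof}
An inner vertex of a side has $k_v\geq2$. Between two inner vertices with $k_v=2$ there is one with $k_v\geq4$, as otherwise the strip of triangles along the side gives a shortcut. So the inner vertices of each side contribute at most $1$ to \eqref{eq:GB}. Each vertex where sides meet contributes at most $2$. Hence $\sum_{v\notin\partial\Sigma}(k_v-6)\leq12$.
\end{proof}

\section{Flat parts of taut diagrams}\label{sec:flat}

In this section we work in the universal cover of a taut diagram. Applying (S1) and (F1) to the two pentagons formed by a vertex $q$ and half of a hexagon, we get:
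\begin{itemize}
\item[(F3)] A vertex $q\in Y$ related by $\simeq$ to two opposite vertices of the hexagon around a flat vertex is adjacent to all six.
\end{itemize}

A \textbf{wedge} $(v;w,w')$ is a flat vertex $v$ together with an angle of a triangle $vww'$ at $v$. If $w$ is flat, then the parallel translate of the wedge along $vw$ is a wedge at $w$, and similarly for $w'$. These are its \textbf{successors}.

Let $h=d(H,\cdot)$ with $H$ convex, and let $u,w,w',u'$ be consecutive on the hexagon around $v$. The wedge $(v;w,w')$ is \textbf{ascending} if
\[
h(u)=h(v)=h(u')\quad\text{and}\quad h(w)=h(w')=h(v)+1.
\]
The second assertion below is a version of Elsner's theorem on flat minimal surfaces \cite{Els}.

\begin{lm}\label{lm:ascend}
A successor of an ascending wedge is ascending. Consequently, the vertices of any sequence of successive wedges map to a geodesic of $Y$. This uses only \textup{(F1)} at these vertices and \textup{(F2)} at the edges between them.
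\end{lm}

\begin{proof}
Let $h(v)=n$, and let the hexagon around $w$ be $v,w',t,t',s,u$. The successor at $w$ is $(w;t,t')$. The simplex $\pi(w)$ contains $u$ and $v$, so by (F1) it contains none of $s,t,t'$. Thus $h(s)=n+1$ and $h(t),h(t')\geq n+1$.

Suppose that $h(t)=n+1$ or $h(t')=n+1$, and take $q$ in $\pi(wt)$ or $\pi(wt')$ respectively. Then $q\simeq u$ and $q\simeq v$. Since $t$ is opposite to $u$, and $t'$ to $v$, (F3) shows that $q$ is adjacent to the whole hexagon around $w$. In particular $q\in\pi(w')$, so $q\simeq u'$. By (F3) applied to $u,u'$, it is also adjacent to the whole hexagon around $v$. This contradicts (F2), so the successor is ascending.

For the second assertion, let $H$ be the edge of the first hexagon opposite to the first wedge. That wedge is ascending by (F1), so $h$ increases by $1$ at each step.
\end{proof}

A vertex $t$ is \textbf{$R$-deep} if all vertices within distance $R$ of it in the diagram are flat. Developing the triangulation then gives a simplicial \textbf{chart} from $\E_R$ to the diagram that sends $0$ to $t$. A geodesic of $\E$ uses at most two directions, and they are adjacent. So by Lemma~\ref{lm:ascend} the induced map $\E_R\to Y$ is isometric.

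\begin{lm}\label{lm:many}
Let $h=d(z,\cdot)$ for a vertex $z\in Y$, let $k\geq2$, and let $t$ be $(2k+2)$-deep. Within distance $2k+1$ of $t$ there are $k-1$ distinct vertices that have the same value of $h$ and carry ascending wedges.
\end{lm}

\begin{proof}
We work in the chart $\E_{2k+2}$. We first claim that if the $2$-ball about $v$ lies in the chart, then $h$ exceeds $n=h(v)$ somewhere on that ball.

Suppose not. Then $n\geq2$, since the ball has diameter $4$. For each neighbour $w$ of $v$ we find $q_w\in\pi(v)$ adjacent to the whole hexagon $x_0,\dots,x_5$ around $w$. If $h(w)<n$, take $q_w=w$. Otherwise project the parts of the triangles $wx_0x_1$ and $wx_3x_4$ that lie in $S_n(z)$. This gives $q,q'\in\pi(w)$ with $q\simeq x_0,x_1$ and $q'\simeq x_3,x_4$. By (F3), it suffices to show that $q$ or $q'$ is related to two opposite vertices. If not, then (S1) applied to the pentagons $q,x_1,x_2,x_3,q'$ and $q,x_0,x_5,x_4,q'$ forces $q\simeq x_2$ and $q\simeq x_5$, a contradiction. So $q_w$ exists. For opposite neighbours $w,w'$ of $v$ we have $q_w\simeq q_{w'}$. The ends of the straight path of length $4$ with inner vertices $w,v,w'$ are then at distance at most $3$. This contradiction proves the claim.

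Applying the claim $k+1$ times, we see that $P=\{x\in\E_{2k+2}:h(x)\leq h(t)+k\}$ is a proper subset of $\E_{2k+2}$. It contains $\E_k$. By (S2) it is convex in $\E$, so it is an intersection of half-planes bounded by lattice lines. Let $\rho$ be maximal with $\E_\rho\subset P$, so that $k\leq\rho\leq2k+1$. One of these half-planes omits a vertex of $\E_{\rho+1}$, and hence its boundary contains a side of $\E_\rho$. The outward wedges at the $\rho-1$ inner vertices of that side are ascending.
\end{proof}

A \textbf{diagonal} is a sequence of flat vertices $v_0,\dots,v_m$, together with edges $e_1,\dots,e_m$ having flat ends, subject to two conditions. First, $v_{j-1}$ and $v_j$ are the apexes of the two triangles on $e_j$. Second, $e_j$ and $e_{j+1}$ are opposite sides of the hexagon around $v_j$.

\begin{lm}\label{lm:follow}
If a diagonal satisfies $d(z,v_m)\geq d(z,v_0)+2m-c$, then the distance from $v_0$ to $[v_m,z]_{2m}$ is bounded in terms of $c$ alone.
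\end{lm}

\begin{proof}
Let $h=d(z,\cdot)$, and assume $m\geq1$. Suppose first that $c=0$, so that $h$ increases by $1$ at each term of $v_0,e_1,v_1,\dots,v_m$. Let $0<j<m$. The two vertices of the hexagon around $v_j$ outside $e_j\cup e_{j+1}$ have the same value of $h$ as $v_j$, and each lies in the projection of an end of $e_{j+1}$. So every $q\in\pi(e_{j+1})$ is related to both. By (F3), $q$ is adjacent to both ends of $e_j$. Thus $e_j\subset\pi^2(e_{j+1})$. As $e_m\subset\pi(v_m)$, induction gives $e_1\subset\pi^{2m-1}(v_m)$. Hence $\pi^{2m}(v_m)$ lies in the simplex $\pi(e_1)$, which contains $v_0$.

In general, $h(v_j)-h(v_{j-1})<2$ for at most $c$ indices $j$. These steps cut the diagonal into at most $c+1$ parts to which the first case applies. At each exceptional step, $[v_j,z]_2$ is within distance $4$ of $v_{j-1}$. To concatenate these estimates, note that for $y_0\in[x,z]_i$ the simplices $[y_0,z]_l$ and $[x,z]_{i+l}$ are nested. By (S4), if $y$ is within distance $a$ of $[x,z]_i$, then the distance from $[y,z]_l$ to $[x,z]_{i+l}$ is bounded in terms of $a$. We apply this at most $2c+1$ times.
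\end{proof}

\begin{lm}\label{lm:escape}
There is a universal constant $R_0$ with the following property. Let $D$ be a polygonal disc, $z\in Y$ a vertex, and $t\in D$ a vertex with $d(t,\partial D)>R_0$. Then $D$ has a diagonal $v_0,\dots,v_m$ with
\[
d(t,v_0)\leq R_0,\qquad d(v_m,\partial D)\leq2,\qquad d(z,v_m)=d(z,v_0)+2m.
\]
\end{lm}

\begin{proof}
Put $k=254$ and $R=2k+2$. Consider a shortest path in $D$ from $t$ to $\partial D$. By Lemma~\ref{lm:few}, at most $12(2R+1)$ of its vertices are within distance $R$ in $D$ of a non-flat interior vertex. So if $R_0$ is large, there is an $R$-deep vertex within distance $12(2R+1)$ of $t$. Near it, Lemma~\ref{lm:many} gives $253$ ascending wedges with the same value of $h=d(z,\cdot)$.

Extend each of them to a maximal diagonal. Each step replaces a wedge by a second successor, so $h$ increases by $2$ at each step. The steps are reversible, and the initial wedges have equal values of $h$. Therefore the $253$ terminal wedges are distinct. A wedge $(v;w,w')$ is terminal only if $w$, $w'$ or the other apex over $ww'$ is not flat. A vertex of degree $l$ plays one of these roles for at most $3l$ wedges. Thus at most $3\cdot84=252$ of the diagonals are stopped by interior vertices, and some diagonal is stopped by $\partial D$.
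\end{proof}

\section{Almost fixed points}\label{sec:almost}

In this section $G$ acts locally elliptically on $Y$. By Lemma~\ref{lm:bounded}, each element stabilizes a simplex. For a finite set $S\subset G$ and a vertex $x$, put $|S|_x=\max_{s\in S}d(x,sx)$. By (S4), a bound on $|S|$ at the ends of a directed path gives a bound on $|S|$ along it.

\subsection{Two elements}
The counting argument below replaces Masur's theorem \cite{Masur} on closed geodesics in flat surfaces.

\begin{pr}\label{pr:pairs}
There is a universal constant $C_2$ such that for all $f,g\in G$ some vertex $x$ has $|\{f,g\}|_x\leq C_2$.
\end{pr}

\begin{proof}
Let $\Sigma$ be an oriented taut pair of pants given by Lemma~\ref{lm:taut}. It suffices to bound its number of vertices by a universal constant. Indeed, the mapping class group of a pair of pants is finite. So up to isotopy there are finitely many triangulations of bounded size. In each of them the standard generators are, after a simultaneous conjugation, represented by edge loops of bounded length at one vertex.

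There are at most six boundary vertices, so \eqref{eq:GB} gives
\[
\sum_{v\notin\partial\Sigma}(k_v-6)+\sum_{v\in\partial\Sigma}k_v\leq24.
\]
Hence at most $24$ vertices are not flat, and all degrees are at most $30$. Put $K=720$. It remains to show that no vertex is $(4K+4)$-deep.

Taking the left or the right successor defines two partial injections $\lambda,\rho$ of the finite set of wedges of $\Sigma$. Each is undefined on at most $K$ wedges. There is no closed sequence of successive wedges. Otherwise, by Lemma~\ref{lm:ascend}, its lift would give a geodesic line in $Y$ translated by an element of $\langle f,g\rangle$.

Suppose $c$ is a wedge at a $(4K+4)$-deep vertex. Use the sides of $c$ as basis vectors of the chart, and let $c(i,j)$ be the wedge of $\Sigma$ that is the image of the parallel wedge at $(i,j)$. Let $U$ consist of $c$ and its iterated successors. Then $c(i,j)\in U$ if $i,j\geq0$. If $i,j<0$, then $c(i,j)\notin U$, since there are no closed sequences.

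The partial injection $\delta=\lambda\rho$ maps $U$ into itself and is undefined on at most $2K$ wedges. So $|U\setminus\delta(U)|\leq2K$. For each $j=0,\dots,2K$, the sequence $c(j+t,t)$, $-j-1\leq t\leq0$, starts outside $U$ and ends in $U$. By injectivity of $\delta$ it contains an element of $U\setminus\delta(U)$. Hence $c(p)=c(p')$ for two distinct points $p,p'$ of the chart. The chart then identifies all six wedges at $p$ with their parallels at $p'$. A geodesic of $\E$ from $p$ to $p'$ now gives a closed sequence of successive wedges, a contradiction.
\end{proof}

\subsection{Finitely many elements}
We use Sperner's lemma in the following form. Let the boundary of a triangulated disc be a concatenation of three nontrivial arcs. If the vertices are covered by three sets, the $i$th of which contains the $i$th arc, then some triangle meets all three sets.

\begin{pr}\label{pr:tuples}
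For each $n$ there is a constant $C_n$, depending only on $n$, such that for all $s_1,\dots,s_n\in G$ some vertex $x$ has $|\{s_1,\dots,s_n\}|_x\leq C_n$.
\end{pr}

\begin{proof}
We use induction, starting from Proposition~\ref{pr:pairs}. Let $n\geq3$. In this proof ``bounded'' means bounded in terms of $n$, and $a\approx b$ means that $a-b$ is bounded.

Apply the inductive hypothesis to the elements $s_1^{-1}s_j$ with $j\geq2$. This gives vertices $z$ and $z'=s_1z$ such that $d(s_jz,z')$ is bounded for every $j$. For $i=1,2,3$, the hypothesis also gives a vertex $x_i$ moved a bounded distance by all $s_j$ with $j\neq i$. We may assume that $x_1,x_2,x_3$ are distinct. Let $\gamma_i$ be a directed path joining the two of them other than $x_i$, and put $S_i=\{s_i,s_4,\dots,s_n\}$. Then $|S_i|$ is bounded on $\gamma_i$. Let $D$ be a polygonal disc with sides $\gamma_1,\gamma_2,\gamma_3$. For $p\in\gamma_i$ we have
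\begin{equation}\label{eq:equi}
d(z,p)=d(s_iz,s_ip)\approx d(z',p).
\end{equation}

We claim that at every vertex $t\in D$ one of the three numbers $|S_i|_t$ is bounded. We may assume $d(t,\partial D)>R_0$. Take a diagonal as in Lemma~\ref{lm:escape}. By \eqref{eq:equi},
\[
d(z,t)\approx d(z,v_m)-2m\approx d(z',v_m)-2m\leq d(z',v_0)\approx d(z',t).
\]
The same argument with $z$ and $z'$ exchanged gives the reverse inequality up to a bounded error. So all terms above differ by bounded amounts, and $d(z',v_m)\approx d(z',v_0)+2m$. By Lemma~\ref{lm:follow}, both $[v_m,z]_{2m}$ and $[v_m,z']_{2m}$ are at bounded distance from $v_0$.

Choose $i$ with $d(v_m,\gamma_i)\leq2$, and let $s\in S_i$. By (S4), the simplex $s[v_m,z]_{2m}=[sv_m,sz]_{2m}$ is at bounded distance from $[v_m,z']_{2m}$. So $s$ moves $v_0$, and hence $t$, a bounded distance. This proves the claim.

By Sperner's lemma there is a triangle of $D$ on which $|S_1|$, $|S_2|$ and $|S_3|$ are all bounded.
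\end{proof}

\subsection{A uniform bound}

\begin{pr}\label{pr:uniform}
If $G$ is finitely generated, then there is a constant $C$ such that for every finite $F\subset G$ some vertex $x$ has $|F|_x\leq C$.
\end{pr}

\begin{proof}
Let $S$ be a generating set with $n$ elements. For $g,g'\in G$ choose a vertex $y_{g,g'}=y_{g',g}$ at which $|S\cup\{g,g'\}|\leq C_{n+2}$. Let $A_g$ be a union of directed paths from $y_{g,g}$ to the vertices $y_{g,g'}$, $g'\in G$, and put $o=y_{1,1}$. By (S4) there is a constant $c$, independent of $g$, such that $|S\cup\{g\}|\leq c$ on $A_g$, and $|S|\leq c$ on all directed paths from $o$ to vertices of $A_g$. Let $\mathcal D$ be the family of polygonal discs with $|S|\leq c$ on the boundary.

\emph{Case 1. For some $R$, no disc in $\mathcal D$ has an $R$-deep vertex.}

By Lemma~\ref{lm:few}, there is $R'$ such that every vertex of every $D\in\mathcal D$ is within distance $R'$ of $\partial D$. Then each vertex $x$ of a side of $D$ is within distance $\delta=4R'+2$ of the union of the other sides. To see this, divide $\partial D$ into the two parts of that side determined by $x$, and the rest. Sperner's lemma gives a vertex on each of these three arcs, with mutual distances at most $2R'+1$. The vertex $x$ lies on a geodesic between the first two.

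Choose $g_0\in F$ maximizing $r=d(o,A_{g_0})$. If $r\leq\delta$, then $|F|_o\leq c+2\delta$. Otherwise take $p\in A_{g_0}$ with $d(o,p)=r$. Fix a directed path from $o$ to $p$, and let $x$ be its vertex at distance $\delta+1$ from $p$. Then $d(x,A_{g_0})>\delta$.

Given $g\in F$, take $p'\in A_g$ with $d(o,p')\leq r$. Consider the geodesic polygon with vertices
\[
o,\quad p,\quad y_{g_0,g_0},\quad y_{g_0,g},\quad y_{g,g},\quad p'.
\]
Its sides at $o$ are directed paths starting at $o$, and its other sides lie in $A_{g_0}\cup A_g$. It bounds a disc in $\mathcal D$. So $x$ is within distance $\delta$ of $A_g$, or of a vertex $x'$ on the side from $o$ to $p'$. In the latter case $d(o,x')\geq r-2\delta-1$, so $d(x',p')\leq2\delta+1$. Either way $d(x,A_g)\leq3\delta+1$. Hence $|F|_x\leq c+6\delta+2$.

\emph{Case 2. For every $R$, some disc in $\mathcal D$ has an $R$-deep vertex.}

First, $|S|$ is uniformly bounded on all discs $D\in\mathcal D$. This is clear within distance $R_0$ of $\partial D$. By Lemmas~\ref{lm:escape} and~\ref{lm:follow}, every other vertex is at bounded distance from a simplex $[v,o]_j$ with $d(v,\partial D)\leq2$, and (S4) applies.

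Thus there are isometric maps $E_R\colon\E_R\to Y$ with $|S|$ uniformly bounded on their images. The group $G$ acts on $\lim_\omega(Y,E_R(0))$. The maps $E_R$ converge to a flat $E$ on which each $g\in G$ has bounded displacement. So $G$ preserves $\mathrm{Th}(E)$. By (S5), $\alpha_g=rgE$ is an isometry of $\E$, and uniqueness of $r$ gives $rg=\alpha_gr$. The map $Er$ moves vertices by at most $2$, since any vertex can be substituted into $E$ to give a flat. So $\alpha_g$ has bounded displacement and is a translation.

Suppose $\alpha_g$ is nontrivial. Then $r$ has a $\langle g\rangle$-equivariant section $E'$, which is a flat by (S5). Let $\ell$ be an $\alpha_g$-invariant geodesic line in the graph $\E^1$, and let $N$ be its $1$-neighbourhood. Modulo $\langle\alpha_g\rangle$, the set $N$ has finitely many vertices and finitely many pairs of vertices at distance at most $3$. Represent by a sequence the $E'$-image of one vertex from each orbit. For $\omega$-almost every $R$ this gives an equivariant map $N\to Y$ that preserves all distances at most $3$. Such a map satisfies (F1) and (F2) along $\ell$. By Lemma~\ref{lm:ascend}, $g$ translates a geodesic line of $Y$, a contradiction.

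Hence $rgE(0)=0$ for every $g\in G$, so $g$ moves $E(0)$ by at most $2$. For finite $F$ it follows that $|F|_{E_R(0)}\leq2$ for $\omega$-almost every $R$.
\end{proof}

\section{Distant invariant convex subcomplexes force a fixed point}\label{sec:distant}

Let $H$ be convex, and let $\rho$ be a simplex of $S_k(H)$ with $k\geq1$. The \textbf{trace} of a vertex $u\in S_{k-1}(H)$ is its set of neighbours in $\rho$. By (S2) and (S3), two traces that intersect are nested. So the maximal nonempty traces different from $\rho$, which we call \textbf{blocks}, are pairwise disjoint. A face $\mu\subset\rho$ with $\pi(\mu)\neq\pi(\rho)$ lies in a block.

Two faces are \textbf{separated} in $\rho$ if they lie in different blocks. They are then disjoint, and any vertex of $S_{k-1}(H)$ with a neighbour in each of them belongs to $\pi(\rho)$. Since blocks are proper subsets of $\rho$, we have:
\begin{itemize}
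\item[(B1)] If $\rho=\mu\cup\mu'$, and $\pi(\mu),\pi(\mu')$ both differ from $\pi(\rho)$, then $\mu$ and $\mu'$ are separated.
\item[(B2)] If a group $A$ preserves $H$, if $\rho=A\mu$, and if $\pi(\mu)\neq\pi(\rho)$, then $\mu$ and $a\mu$ are separated for some $a\in A$.
\end{itemize}

\begin{pr}\label{pr:distant}
Let $G=\langle A,B\rangle$ act locally elliptically on $Y$, where each of the subgroups $A$ and $B$ stabilizes a simplex. Suppose that there are $G$-invariant convex subcomplexes arbitrarily far from a given vertex. Then $G$ stabilizes a simplex.
\end{pr}

\begin{proof}
A \emph{chain} of length $m$ and height $k$ is a sequence of simplices $\tau_0,\dots,\tau_m$ in $S_k(H)$, for some $G$-invariant convex $H$, such that consecutive terms are nested, $A$ stabilizes $\tau_0$, and $B$ stabilizes $\tau_m$. The projection of a chain is a chain of the same length.

\emph{Step 1. There are chains of all heights with uniformly bounded length.}

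Choose simplices $\alpha$ and $\beta$ that are single orbits of $A$ and $B$. Join them by a path $v_0,\dots,v_\ell$, and take $H$ at distance at least $k$ from this path. Each of $\alpha,\beta$ lies in one sphere about $H$.

If the path does not lie in one sphere, consider the outermost sphere it meets. Replace each maximal subpath $v_i,\dots,v_j$ in that sphere by vertices chosen from
\[
\pi(v_i),\ \pi(v_iv_{i+1}),\ \dots,\ \pi(v_{j-1}v_j),\ \pi(v_j).
\]
If $i=0$, replace $\alpha$ by $\pi(\alpha)$ and choose the first vertex in it, and do likewise at the other end. Consecutive vertices of the new sequence are related by $\simeq$, and their number at most doubles. After at most $\ell$ such steps everything lies in one sphere of radius at least $k$. The two end simplices, together with the vertices and edges of the path, form a chain of length bounded in terms of $\ell$. Project it to height $k$.

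The least length of a chain of height $k$ is therefore bounded and nondecreasing in $k$. It equals some constant $m$ for all $k\geq k_0$. If $m=0$ we are done, so suppose $m\geq1$.

\emph{Step 2. A periodic sequence of simplices.}

In a chain of length $m$ and height at least $k_0$, the inclusions are strict and alternate in direction. Take such a chain of height $k\geq k_0+2$ with $\tau_0\subset\tau_1$; this direction can be arranged by one projection. Shrinking the odd terms, we may assume that $\tau_i=\tau_{i-1}\cup\tau_{i+1}$ for odd $i<m$, and that $\tau_m=B\tau_{m-1}$ if $m$ is odd. Put $\sigma_i=\pi(\tau_i)$. For $0<i<m$ we have:
\begin{itemize}
\item[(i)] if $i$ is odd, then $\tau_{i-1}$ and $\tau_{i+1}$ are separated in $\tau_i$;
\item[(ii)] if $i$ is even, then $\sigma_{i-1}\cap\sigma_{i+1}=\emptyset$.
\end{itemize}
Statement (i) follows from (B1). If (ii) failed, we could shorten the chain $(\sigma_j)$ by replacing the two terms $\sigma_{i-1},\sigma_i$ with $\sigma_{i-1}\cap\sigma_{i+1}$.

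The simplex $\pi(\sigma_1)$ is not $A$-invariant, since $\pi(\sigma_1),\dots,\pi(\sigma_m)$ is too short to be a chain. By (B2) applied to $A\sigma_1\subset\sigma_0$, there is $a\in A$ with $\sigma_1\cap a\sigma_1=\emptyset$. If $m$ is even, choose in the same way $b\in B$ with $\sigma_{m-1}\cap b\sigma_{m-1}=\emptyset$. If $m$ is odd, use (B2) to choose $b\in B$ such that $\tau_{m-1}$ and $b\tau_{m-1}$ are separated in $\tau_m$.

Put $w=ba^{-1}$. Extend the sequence to all $i\in\mathbb Z$ by $\tau_{-i}=a\tau_i$ for $0\leq i\leq m$, and $\tau_{i+2m}=w\tau_i$. This is consistent, and $\tau_{m+1}=b\tau_{m-1}$. With $\sigma_i=\pi(\tau_i)$, statements (i) and (ii) now hold for all $i\in\mathbb Z$.

\emph{Step 3. The element $w$ has unbounded orbits.}

Choose vertices $p_i\in\tau_i$ and $q_i\in\pi(\sigma_i)$ for even $i$, and $u_i\in\sigma_i$ for odd $i$. The $p$'s, $u$'s and $q$'s lie at distances $k$, $k-1$ and $k-2$ from $H$. They define a simplicial map from a strip of three rows in $\E$, in which the hexagon around $u_i$ is
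\[
u_{i-2},\ p_{i-1},\ p_{i+1},\ u_{i+2},\ q_{i+1},\ q_{i-1}.
\]

We check (F1). No $p$ is related to a $q$. If $u_{i-2}$ were adjacent to $p_{i+1}$, then (i) would put it in $\sigma_i$, contrary to (ii). Similarly, $u_{i+2}$ is not adjacent to $p_{i-1}$. By (S3), $u_{i-2}\not\simeq u_{i+2}$, and neither $q_{i-1}$ nor $q_{i+1}$ is adjacent to both. This covers all nonconsecutive pairs.

We check (F2). A vertex related to the eight vertices around $u_iu_{i+2}$ lies in $S_{k-1}(H)$ and is adjacent to $p_{i-1},p_{i+1},p_{i+3}$. By (i) it lies in $\sigma_i\cap\sigma_{i+2}$, contrary to (ii).

By Lemma~\ref{lm:ascend}, the $u_i$ form a geodesic line. As $u_{1+2mj}\in w^j\sigma_1$, the orbits of $w$ are unbounded. This contradicts local ellipticity.
\end{proof}

\section{Proofs of Theorems \ref{thm:A}--\ref{thm:D}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(1) Suppose that $G$ has no hyperbolic element. Let $Q$ be the free group on the letters $s_1,\dots,s_n$, acting on $X$ through $G$. For each word $w$ among the $s_i$ and the $s_is_j$ with $i<j$, choose $k\geq1$ and a vertex $x_w$ of the subdivided $X_c$ fixed by $w^k$. Let $\ell_w$ be the axis of $w$ in the Cayley tree of $Q$. For each coset $q\langle w^k\rangle$, attach to the Cayley tree a cone over $q\ell_w$.

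The resulting complex $P$ is simply connected. The group $Q$ acts on it with finitely many orbits of cells, and freely away from the cone tips. Send the tip corresponding to $q\langle w^k\rangle$ to $qx_w$. Since $X_c$ is simply connected, this extends to an equivariant map $P\to X_c$. Proposition~\ref{pr:tree} gives equivariant maps $P\to T\to X_c$ with $T$ a tree. Each $w^k$ fixes a point of $T$, and hence so does each $w$. By Serre's criterion \cite[I.6.5, Corollary 2]{Serre}, if the generators and their pairwise products fix points of a tree, then so does the whole group. The image in $X_c$ of a point fixed by $Q$ is fixed by $G$.

(2) Let $N$ bound the orders of vertex stabilizers. The stabilizer of any point of $X_c$ permutes a finite nonempty set of vertices of $X^1$, so it is finite. By (1), every finitely generated subgroup of $G$ is finite.

Suppose that $G$ is infinite, and take a finite subgroup $K$ of order greater than $2N$. It fixes no point of $X^1$, so its fixed points are cone tips. Suppose it fixes two. Let $P$ be the suspension of a Cayley graph of $K$ on which $K$ acts freely. Then $P$ is simply connected and maps equivariantly to $X_c$, with the two poles going to these tips. By Proposition~\ref{pr:tree}, the tips are images of two $K$-fixed points of a tree. The segment between those points maps to a $K$-fixed path joining the tips. Such a path meets $X^1$, which is impossible.

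Thus $K$ has a unique fixed point. For each $g\in G$ the group $\langle K,g\rangle$ has a fixed point, which must be this one. So $G$ fixes it and is finite, a contradiction.

Finally, if $G$ is nontrivial and acts freely on $X^1$, then its fixed point lies in an open cone. Hence $G$ stabilizes the corresponding cell.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The group acts on the simplified universal cover of its graphical complex. This cover is a simply connected graphical $C(6)$ complex, and the action on its $1$-skeleton is free \cite[\S\S2--3]{DG}. Apply Theorem~\ref{thm:C}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $G=\langle s_1,\dots,s_l\rangle$ act locally elliptically on $Y$. By Lemma~\ref{lm:bounded}, it suffices to show that the orbit of a vertex $o$ is bounded. Exhaust $G$ by finite sets $F_1\subset F_2\subset\cdots$, and use Proposition~\ref{pr:uniform} to choose vertices $x_n$ with $|F_n|_{x_n}\leq C$. If $r=\lim_\omega d(o,x_n)$ is finite, then $d(o,go)\leq2r+C$ for all $g\in G$. So assume that it is infinite.

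The complex $Y$ embeds isometrically and equivariantly in $Y'=\lim_\omega(Y,o)$. In particular, the action on $Y'$ is locally elliptic. For a vertex $v=(v_n)$ of $Y'$ put
\[
b(v)=\lim\nolimits_\omega\bigl(d(v_n,x_n)-d(o,x_n)\bigr).
\]
The function $b$ is $1$-Lipschitz and vanishes at $o$. It is unbounded below along a limit of geodesics from $o$ to $x_n$. Its sublevel sets are convex, because balls in $Y$ are convex. Moreover, $|b(gv)-b(v)|\leq C$ for all $g$ and $v$. Therefore
\[
H_k=\{v: b(gv)\leq-k\text{ for all }g\in G\}
\]
spans a nonempty $G$-invariant convex subcomplex at distance at least $k$ from $o$.

Each $\langle s_j\rangle$ stabilizes a simplex by Lemma~\ref{lm:bounded}. Apply Proposition~\ref{pr:distant} inductively with $A=\langle s_1,\dots,s_{j-1}\rangle$ and $B=\langle s_j\rangle$. We conclude that $G$ stabilizes a simplex of $Y'$. Hence $Go$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
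A systolic complex with a proper cocompact action is finite-dimensional, and its simplex stabilizers have order at most some $N$. By Theorem~\ref{thm:D}, every finitely generated torsion subgroup has order at most $N$. So no torsion subgroup contains $N+1$ distinct elements.
\end{proof}

\section{Automatic continuity}\label{sec:ac}

We argue as in \cite{Duda,DG}. Let $\mathcal G$ be the class of groups whose torsion subgroups satisfy the descending chain condition on subgroups, and which contain no copy of $\mathbb Q$, of the $p$-adic integers, or of a Pr\"ufer $p$-group, for any prime $p$. This class is closed under taking subgroups.

\begin{proof}[Proof of Theorem~\ref{thm:E}]
By \cite[Proposition 11.1]{Duda}, a systolic group lies in $\mathcal G$ as soon as its torsion subgroups satisfy the descending chain condition. By Theorem~\ref{thm:B} they always do. Thus $H\in\mathcal G$, and \cite[Theorem B]{KMV} gives the stated conclusion for every group in $\mathcal G$.
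\end{proof}

\end{document}
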